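# Hyperbolicity and homoclinic bifurcations for flows: Palis's $C^1$ density conjecture for vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every vector field on a closed manifold of any dimension is a $C^1$-limit of vector fields that are hyperbolic, or have a homoclinic tangency, a heterodimensional cycle, or a homoclinic loop at a singularity. More precisely, for a generic vector field far from tangencies and heterodimensional cycles, every chain-recurrence class without singularities is hyperbolic.

## 1. Introduction

### 1.1 Obstructions to hyperbolicity for flows

**a- The conjecture.** A vector field is *hyperbolic* if its chain-recurrent set is hyperbolic. Three configurations prevent this:

- a *homoclinic tangency* of a hyperbolic periodic orbit;
- a *heterodimensional cycle* between two hyperbolic periodic orbits of different indices;
- a *singular cycle*, whose simplest form is an orbit homoclinic to a hyperbolic singularity.

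Palis conjectured that vector fields showing one of them are dense outside the closure of the hyperbolic ones; see [P] and [CY1, Conjecture 1].

**b- Earlier results.** For diffeomorphisms in the $C^1$ topology, Pujals and Sambarino [PS] settled the case of surfaces. Crovisier and Pujals [CP] proved in any dimension that, generically and far from tangencies and cycles, finitely many hyperbolic attractors have dense basins. Recently F. Yang and J. Yang [YY] announced the full conjecture for diffeomorphisms, with proofs that they describe as not yet fully checked.

For flows, the conjecture was proved in dimension three by Arroyo and Rodriguez Hertz [AR], and strengthened there by Crovisier and Yang [CY2]. In higher dimension, Xiao and Zheng [XZ] obtained the weaker alternative between Morse–Smale flows and horseshoes, in the absence of singularities.

**c- Main result.** Let $M$ be a closed manifold.

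**Main theorem.** *Every $C^1$ vector field on $M$ can be $C^1$-approximated by one which is hyperbolic, or has a homoclinic tangency, or has a heterodimensional cycle, or has an orbit homoclinic to a hyperbolic singularity.*

Let $\mathcal U$ be the open set of vector fields that are not limits of fields with a homoclinic tangency or a heterodimensional cycle. The main theorem comes from the next statement, which also applies in the presence of Lorenz-like sets.

**Theorem 1.** *For generic $X\in\mathcal U$, every chain-recurrence class without singularities is hyperbolic.*

By suspension one recovers the statement for diffeomorphisms announced in [YY]. No result of [YY] is used here.

### 1.2 Outline of the proof

A non-hyperbolic class contains a set with a weak central line bundle. There are two situations.

**a- Weak periodic orbits in the class.** The absence of cycles provides many strong stable discs that the class cannot reach. We call them gaps. They form a backward invariant family. Hence central lengths, divided by the distance to the gaps, essentially do not increase, as in the Schwarz–Pick lemma. Pushing away from the gaps makes them decrease, except where the push is linear. There we prescribe exactly how the distance evolves, which removes the distortion of the $C^1$ flow. This perturbation is the main new tool.

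**b- Sets whose central exponents all vanish.** These sets have zero entropy and, when no periodic orbit is attached to them, a cross-section. We make their strong bundles jointly integrable and then make the central dynamics hyperbolic.

**Plan of the paper.** Section 2 states Theorems 2 and 3 and deduces the results above. Theorem 2 is proved in Section 3, and Theorem 3 in Sections 4 and 5.

### 1.3 Remarks on sources and scope

The classification of central dynamics comes from [C2, C3], and the use of central arcs from [BGW]. The argument with record times in Section 2.5 is a version of Liao's selecting lemma [L2]. The idea of treating aperiodic classes by separating positive from small entropy, and of reducing the latter to one-dimensional maps, is taken from the outline in [YY]. The function in Section 5.1 is a variant of the width function of [ACP].

We do not prove that classes containing singularities are multisingular hyperbolic, which would be the full analogue of [CY2]. Our perturbations are small only in the $C^1$ topology.

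## 2. Non-singular classes far from tangencies and cycles

### 2.1 Notation and known results

We write $\varphi_t$ for the flow of $X$ and $\psi_t$ for the linear Poincaré flow on the normal bundle. Exponents and indices refer to $\psi_t$. Local invariant manifolds are often projected along the flow to small normal discs, and then iterated by holonomy.

A *block* is a compact set $V$ without singularities whose maximal invariant set $\operatorname{Inv}(V)$ lies in its interior. Blocks may be taken from a fixed countable family. Given a block, $x\rightsquigarrow y$ means that arbitrarily fine pseudo-orbits in $V$ lead from $x$ to $y$. This defines the *classes of $V$*. Every non-singular chain-recurrence class is a class of some block.

A *central splitting* over a non-singular compact invariant set is a dominated splitting $E\oplus L\oplus F$ of the normal bundle with $\dim L=1$. The bundles $E$ and $F$ may be zero. Put $S_t(x)=\log\|\psi_t|L_x\|$, and let $\beta>0$ be an exponential rate of domination. The exponent of a measure along $L$ is its *central exponent*. The set is *neutral* if all its invariant measures have central exponent zero. In that case $E$ is uniformly contracted and $F$ is uniformly expanded.

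For $0<\chi<\beta/2$ we use the usual stable manifold theorem at hyperbolic times:

- if $S_t(x)\le C-\chi t$ for all $t\geq0$, then $x$ has a stable disc of uniform size tangent to $E\oplus L$;
- if $S_t(\varphi_{-t}x)\ge -C-\chi t$ for all $t\geq0$, then $x$ has an unstable disc of uniform size tangent to $F$.

We need the following results for $X\in\mathcal U$. Several were first written for diffeomorphisms; for their use with flows see [GY, XZ].

**(T1) Domination** [W2, W3, GY]. Periodic orbits of large period have uniformly dominated splittings $E\oplus L\oplus F$ with $\dim L\le1$. The bundle $L$ carries the exponents lying in a fixed neighborhood of $0$. For a fixed $N$, the orbit averages of $\log\|\psi_N|E\|$ and $\log\|\psi_{-N}|F\|$ are uniformly negative.

**(T2) Connecting lemma** [H, WX, W4]. Given a neighborhood of $X$, there are $\varrho,T>1$ such that the following holds for $z$ in a compact set of regular non-periodic points and all small $r$. Suppose that $p,q$ lie outside the tube $\varphi_{[0,T]}B(z,r)$, and that a forward segment from $p$ and a backward segment from $q$ reach $B(z,r/\varrho)$. Then a field of the neighborhood, equal to $X$ outside the tube, has an orbit from $p$ to $q$. By construction this orbit lies in the union of the tube and the two segments.

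**(T3) Liao's shadowing** [L1, GY]. Fix $0<\chi<\beta/4$ and a non-singular set with a central splitting. Consider an orbit segment of length $n$ with $S_k(x)\le-\chi k$ and $S_k(\varphi_{n-k}x)\ge-2\chi k$ for $1\le k\le n$. If it is long and its endpoints are close enough, it is shadowed as closely as desired by a periodic orbit.

**(T4) Strong connections** (see [BD] and [CP, §2]). Fix a central splitting with $E,F$ uniform. There is $\eta_0>0$ such that no field close to $X$ has a periodic orbit near the set, with central exponent in $(-\eta_0,\eta_0)$, whose strong stable and strong unstable manifolds meet outside the orbit. Indeed, a perturbation of size $O(\eta_0)$ in an arbitrarily thin tube splits the orbit into two of different indices, joined along the center. The strong connection then yields a heterodimensional cycle.

**(T5) Central models** [C2, §2], [C3, §2], [XZ]. Let $\Lambda$ be chain-transitive with a central splitting. Take locally invariant curves tangent to $L$ for the time-one holonomy. Their halves form one or two chain-transitive families, the *sides*. In any prescribed neighborhood of $\Lambda$, one of the following holds.

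- A chain-transitive set contains $\Lambda$ and a non-trivial central segment.
- Each side is *forward trapped* or *backward trapped*, or both. This means that it has arbitrarily thin strips mapped into their interiors by the holonomy, or by its inverse. On a side that is not forward trapped, $\Lambda\rightsquigarrow y$ for all $y$ in a uniform strip. On a side that is not backward trapped, $y\rightsquigarrow\Lambda$ for all $y$ in a uniform strip.

Suppose that all sides are forward trapped and $E$ is contracted. Then periodic orbits near $\Lambda$ have thin trapped plaques tangent to $E\oplus L$. Every point of these plaques converges to a periodic orbit contained in them.

**(T6) Twisted sets** [C3, Proposition 3.2]. Consider a non-periodic minimal set of a diffeomorphism, partially hyperbolic with one-dimensional center. For nearby points let $\Delta(x,y)$ be the signed central distance from $W^{uu}_{loc}(x)$ to $W^{ss}_{loc}(y)$. If $\Delta(x,y)\Delta(y,x)\ge0$ for all sufficiently close pairs, a small perturbation creates a nearby periodic orbit with a strong connection. This is a local statement, and we apply it to a return map.

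From now on $X\in\mathcal U$ is generic in the following sense.

**(G1)** Its singularities and periodic orbits are hyperbolic.

**(G2)** [BC, ABCDW] A class $H$ of a block that contains a periodic orbit $q$ is the homoclinic class of $q$ in the block. It is the Hausdorff limit of periodic orbits of $H$ whose exponents tend to those of $q$. All its periodic orbits have the same index, since otherwise a perturbation gives a heterodimensional cycle.

**(G3)** [C1, W1] Every non-singular chain-transitive set is a Hausdorff limit of periodic orbits. Every ergodic measure with non-singular support is a limit of periodic measures whose supports converge to its own.

**(G4)** (Franks' lemma [BGV].) If periodic orbits whose $(i+1)$-th exponent tends to zero converge to $\Lambda$, then there are such sequences of index $i$ and of index $i+1$.

**(G5)** $X$ lies on the boundary of none of the following countably many open sets.

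- For a block $V$: the interior of the set of fields whose ergodic measures in $V$ are all hyperbolic.
- For a block $V$ and a continuation $p_Y$ of a periodic orbit: the set of fields $Y$ for which the class of $p_Y$ has a dominated splitting whose first bundle is uniformly contracted and has dimension $\operatorname{ind}p$.

### 2.2 Periodic orbits with large invariant manifolds

A *record* of a real function is a time at which it is at least as large as at all earlier times.

**Lemma 2.1.** *Let periodic orbits $\gamma_n$ converge to a non-singular set $\Lambda$. The following relations hold for large $n$, inside any given neighborhood of $\Lambda$.*

1. *If the exponents of $\gamma_n$ stay away from zero, then $\gamma_n\rightsquigarrow\Lambda\rightsquigarrow\gamma_n$.*
2. *Suppose one exponent tends to zero, and consider the central splitting given by (T1). If $\Lambda$ carries a measure with negative central exponent, then $\gamma_n\rightsquigarrow\Lambda$. If it carries one with positive central exponent, then $\Lambda\rightsquigarrow\gamma_n$.*

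*Proof.* (1) By (T1) there are $N,\kappa>0$ such that $a=\frac1N\log\|\psi_N|E^s\|$ and $b=-\frac1N\log\|(\psi_N|E^u)^{-1}\|$ satisfy $b-a\ge2\kappa$ and have averages below $-\kappa$ and above $\kappa$. Some convex combination of $a+\kappa$ and $b-\kappa$ has average zero. At a maximum of its primitive, $\gamma_n$ has stable and unstable discs of uniform size. (If one bundle is zero, use $a$ or $b$ alone.) Limits of these points have such discs too, and the discs cross.

(2) For small $\chi$, the function $S_t+\chi t$ tends to $\pm\infty$ along $\gamma_n$ as $t\to\pm\infty$. It has drops of size tending to infinity with $n$, because $\gamma_n$ follows typical orbits of the negative measure. Choose $x_n\in\gamma_n$ at a record followed by a long interval without records. Then $x_n$ has a uniform unstable disc tangent to $F$. A limit $x$ of the $x_n$ satisfies $S_t(x)\le-\chi t$, so its stable disc crosses these discs. The other assertion is symmetric. ∎

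**Lemma 2.2.** *A non-hyperbolic class $H$ of a block contains a Hausdorff limit of periodic orbits with an exponent tending to zero.*

*Proof.* Otherwise all periodic orbits near $H$ lie in $H$, by Lemma 2.1, and so have the same index. By (T1) and (G3), their splittings extend to a dominated splitting of $H$. Every ergodic measure has negative exponents on its first bundle and positive exponents on the second. Hence $H$ is hyperbolic. ∎

By (G3) and Lemma 2.1, the support of a hyperbolic ergodic measure is chain-related to the periodic orbits that approximate it.

Suppose now that a central splitting has $E,F$ uniform. In a small normal disc take affine coordinates $(s,t,u)$ adapted to the splitting, with the maximum norm. A continuum $\Gamma$ of the invariant set in this disc is *central* if it is non-trivial and the oscillation of $t$ on it is at least $\operatorname{diam}\Gamma/10$.

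**Lemma 2.3.** *A small central continuum $\Gamma$ contains a point $m$ with the following property. Every local strong stable manifold passing near $m$ meets $W^{uu}_{loc}(\Gamma)$, and every local strong unstable manifold passing near $m$ meets $W^{ss}_{loc}(\Gamma)$.*

*Proof.* Take $m$ at mid-height. For $q$ near $m$ and $y\in\Gamma$, the continuous function $\Delta(y,q)$ equals $t(m)-t(y)+o(\operatorname{diam}\Gamma)$. It therefore vanishes somewhere on $\Gamma$. The same holds for $\Delta(q,y)$. ∎

### 2.3 Weak classes

A class $H$ of a block is *weak* if it contains periodic orbits with an exponent tending to zero. Reversing time if necessary, we always take these exponents negative.

**Lemma 2.4.** *A weak class $H$ has a central splitting for which its periodic orbits have index $\dim E+1$ and all central exponents are non-positive. In particular $E$ is uniformly contracted. Moreover $H$ is the Hausdorff limit of periodic orbits $R_n$ with $H\not\rightsquigarrow R_n$.*

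*Proof.* The splitting comes from (G2) and (T1). By (G4), $H$ is the limit of orbits $R_n$ of index $\dim E$ with central exponent tending to zero. They are not in $H$, by (G2). Lemma 2.1(2) gives $R_n\rightsquigarrow H$, so $H\not\rightsquigarrow R_n$. The same lemma then excludes positive central exponents. ∎

We consider the following condition on a weak class.

$(*)$ *For every minimal set $K\subset H$ that is neutral for this splitting, and every neighborhood $U_0$ of $H$, there is a disc tangent to $E\oplus L$ at a point of $K$ all of whose points $y$ have their forward orbit in $U_0$ and satisfy $y\rightsquigarrow H$.*

**Theorem 2.** *No weak class satisfies $(*)$.*

### 2.4 Neutral minimal sets

**Theorem 3.** *Every neighborhood of a neutral minimal set $K$ contains a chain-transitive set that contains $K$ and a periodic orbit.*

### 2.5 Hyperbolicity of the classes: proof of Theorem 1 and of the main theorem

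Suppose that $H$ is a non-hyperbolic class of a block.

*Claim 1. $H$ is weak.*

Take $\Lambda\subset H$ from Lemma 2.2, with its central splitting. If $\Lambda$ has central exponents of both signs, Lemma 2.1(2) proves the claim. If it contains a neutral minimal set, Theorem 3 does.

We may thus assume that all central exponents on $\Lambda$ are non-positive, and that each minimal subset carries a negative one. The limit of the periodic measures has an ergodic component $\nu$ with central exponent zero. Fix a small $\chi>0$. An ergodic measure with central exponent in $(-4\chi,0)$ is hyperbolic, and gives a periodic orbit of $H$ with an exponent in this interval. Assume there is no such measure.

Each minimal subset then contains a point with $S_k\le-3\chi k$ for all $k\geq1$. Consider $V_k=S_k+2\chi k$, for integer $k$, along a $\nu$-typical orbit. It tends to $+\infty$. By compactness, for each $\ell$ there is $T(\ell)$ such that, within time $T(\ell)$ after any record, there is a record followed by at least $\ell$ non-records.

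Given $m$, choose large integers $\ell_m,\dots,\ell_1$ in this order, with $\chi\ell_j\gg T(\ell_{j+1})+1$. Let $t_1$ be a record followed by $\ell_1$ non-records. Starting from the first record after $t_j$, find within time $T(\ell_{j+1})$ a record $t_{j+1}$ followed by $\ell_{j+1}$ non-records.

On $[t_j,t_{j+1}]$ we have $V_k-V_{t_j}\le\chi(k-t_j)$, and $t_{j+1}$ is a record. So this segment satisfies the inequalities of (T3), and so do concatenations of consecutive segments. For $m$ large, two of the $m$ endpoints are arbitrarily close. We obtain periodic orbits accumulating inside $\Lambda$, with central exponent in $[-3\chi,-\chi/2]$. They lie in $H$ by Lemma 2.1(1). As $\chi$ is arbitrary, Claim 1 follows.

*Claim 2. $H$ satisfies $(*)$.*

Let $K\subset H$ be neutral and minimal. Theorem 3 gives a chain-transitive set $A\supset K$ containing a periodic orbit, so close to $K$ that $E,F$ are uniform near $A$. It lies in $H$, so that orbit is attracting along $L$.

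Apply (T5) to $A$. A central segment would lie in $H$, and Lemma 2.3 would give $H\rightsquigarrow R_n$, contradicting Lemma 2.4. No side is backward trapped, because of the attracting orbit. So all sides are forward trapped and lead to $A$. Saturating a short central curve by strong stable discs gives $(*)$.

The two claims contradict Theorem 2. This proves Theorem 1.

For the main theorem, take a generic $X\in\mathcal U$. If the class of a singularity is non-trivial, it contains regular points of both its invariant manifolds. The connecting lemma for pseudo-orbits [BC] then creates a homoclinic loop. Otherwise every class is hyperbolic, hence isolated in the chain-recurrent set. There are then finitely many classes, and $X$ is hyperbolic. ∎

## 3. Pushing away from the gaps: proof of Theorem 2

Let $H$ be a weak class of a block $V$ satisfying $(*)$, and let $p\subset H$ be a periodic orbit. We construct fields arbitrarily close to $X$ for which $E\oplus L$ is uniformly contracted on the class of the continuation of $p$. By (G5) the same then holds for $X$, which is absurd.

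Multiply $X$ by a constant so that, for all times $t\ge1/2$, the domination and the contraction of $E$ hold with a factor as large as needed. The letter $C$ and the symbol $O(\cdot)$ denote bounds depending only on $X$ and $H$, unless stated otherwise. Two constants $K_0,c_1$ of the same kind appear below. After them we choose
$$1\gg\varepsilon\gg\kappa\gg\tau\gg\theta\gg\eta\gg w,\qquad \eta\le\theta^3 .$$

### 3.1 Gaps

Between the choices of $\eta$ and $w$, we fix a small neighborhood $U\subset V$ of $H$ and the following smooth objects on it:

- a unit vector $e$ and a one-form $\omega$, defined up to a common sign, with $\omega(e)=1$, where $e$ approximates $L$ and $\ker\omega$ approximates $E\oplus\mathbb RX\oplus F$;
- a function $\lambda$ approximating $\frac d{dt}S_t|_{t=0}$, and a function $b$.

Put $D_t(x)=\exp\int_0^t\lambda(\varphi_sx)\,ds$. We take the approximations so accurate that, for orbit segments in $U$ of length at most $30$,
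$$D\varphi_t\,e=D_te+O(\eta^2)\ \bmod X,\qquad \varphi_t^*\omega=D_t\omega+O(\eta^2),$$
and
$$D_t(x)\le \exp\big(\eta+b(\varphi_tx)-b(x)\big)\quad (t\ge0).\tag{1}$$
The function $b$ exists because all central exponents are non-positive.

We also fix a small radius $\rho$ and a much smaller neighborhood $U_0$ of $H$. An *$s$-disc* is a closed disc of radius $\rho$, centered in $U$ and tangent to the cone of width $\eta^2$ around the strong stable bundle. Local strong stable manifolds of points whose forward orbit stays in $U_0$ are $s$-discs.

Let $T_\alpha$ be the open set reached from $H$ by $\alpha$-pseudo-orbits in $V$ with time steps at least $1/2$. As $\alpha\to0$, its closure decreases to $\mathcal A=\{y:H\rightsquigarrow y\}$. Let $\mathcal G_\alpha$ be the closure of the set of centers of $s$-discs disjoint from $T_\alpha$. Its points are the *gaps*.

Pull such a disc back by a time $t\ge1/2$, along an orbit in $U$. It becomes longer, stays in the cone, and avoids $\overline{T_\alpha}$. Thus a neighborhood of the central part of the new disc consists of gaps. We refer to this as backward invariance.

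Let $\Xi$ be the set of $y\rightsquigarrow H$ whose forward orbit stays in $U_0$.

**Lemma 3.1.** *$\Xi$ lies in the closure of $\bigcup_\alpha\mathcal G_\alpha$.*

*Proof.* Let $y\in\Xi$. If its strong stable $s$-disc misses $\mathcal A$, then $y$ is a gap for small $\alpha$. Otherwise that disc contains a point of $H$, so $\varphi_ty$ is asymptotic to an orbit of $H$ along a strong stable leaf. The strong stable discs of the orbits $R_n$ miss $\mathcal A$, and they accumulate on $\varphi_ty$ for $t$ large. Pull them back. ∎

An *$F$-disc* is a disc in a normal section tangent to a fixed thin cone around $F$. Fix $\chi=\beta/10$.

**Lemma 3.2.** *Let $z\in H$ be such that $S_t(z)+2\chi t$ is bounded below for $t\ge0$, and let $r>0$. Every $F$-disc of radius $r$ centered close enough to $z$ meets $\Xi$.*

*Proof.* The function $S_t(z)+3\chi t$ tends to infinity. At its records, the image of an $F$-disc centered at $z$ contains an $F$-disc of a fixed radius centered at $\varphi_tz$.

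If the intervals between records are unbounded, the record points accumulate on a point with $S_t\le-3\chi t$. The image discs cross its stable disc.

If the intervals are bounded, the discs have definite size at all times. Take a minimal set in the limit set of $z$. Either it has a negative central exponent, hence a point with a stable disc tangent to $E\oplus L$, or it is neutral and has the disc given by $(*)$. Again there is a crossing.

In each case the crossing is transverse and occurs at a finite time, so it persists for nearby discs. ∎

### 3.2 The distance to the gaps

The number $\alpha$ will be chosen after $w$, and no estimate depends on it. We work on a fixed neighborhood of $H$ whose orbit segments of length $30$, in both directions, lie in $U_0$. Define
$$\|v\|=|\omega(v)|+\eta\,|v-\omega(v)e|,\qquad 
\delta_0(x)=\min\Big(w\exp b(x),\ \min_{y\in\mathcal G_\alpha}\|\exp_x^{-1}y\|\Big).$$
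We call $a=\omega(v)$ the *height* and $o=\eta|v-\omega(v)e|$ the *offset* of $y=\exp_xv$ relative to $x$.

Let $1\le t\le20$, and take a gap of height $a$ and offset $o$ close to $\varphi_tx$. Pull it back. Then slide it along its disc and along the flow, so as to cancel its strong stable and flow components. Its $F$-component has been contracted relative to $L$. We obtain a gap whose coordinates $(a',o')$ relative to $x$ satisfy
$$|D_ta'-a|\le C\eta(|a|+o),\qquad D_t\,o'\le o/10+C\eta(|a|+o).\tag{2}$$

Write $x+te$ for $\exp_x(te)$, and set
$$f_s(t)=\delta_0\big(\varphi_s(x+te)\big)/D_s(x).$$
For small $t$, these functions are $(1+C\eta)$-Lipschitz. A displacement in $\ker\omega$ changes them by at most $C\eta$ times its length. By (1) and (2),
$$f_s\le(1+C\eta)f_{s'}\qquad\text{for }1\le s'-s\le20.\tag{3}$$

Average in time: $\hat\delta(x)=\int_{-1}^0f_s(0)\,ds$. This function is $C$-Lipschitz, and
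$$X\hat\delta=\lambda\hat\delta+J,\qquad J=f_0(0)-f_{-1}(0)\ge-C\eta\,\hat\delta .\tag{4}$$
Here is the justification of the last inequality. By (3), $J\ge-C\eta f_{-1}(0)$, so we need $f_{-1}(0)\le C\hat\delta$. To ensure this, replace $\mathcal G_\alpha$ from now on by $\varphi_{[-1,0]}\mathcal G_\alpha$. This preserves (2) and Lemma 3.1, keeps the gaps disjoint from $H$, and makes them backward invariant for all positive times. Then $f_{-1}(0)\le Cf_s(0)$ for $s\in[-1,0]$.

The set $Z=\{\hat\delta=0\}$ is locally backward invariant, and $\varphi_{-1}Z\subset\operatorname{int}Z$. It is disjoint from $H$.

Let $d=\hat\delta(x)>0$. Call $x$ *good* if $d\le w^{5/4}$ and $|f_s(0)-d|\le d/50$ for $s\in[-2,0]$.

**Lemma 3.3.** *If $x$ is good and $s\in[-1,0]$, there are $a_s,b_s\in(0,+\infty]$ with*
$$f_s(t)=\min(a_s+t,\ b_s-t)+O(\eta d)\qquad\text{for }|t|\le2d/3 .$$

*Proof.* The truncation by $w\exp b$ is inactive. Divide heights and offsets at $\varphi_sx$ by $D_s(x)$. A gap realizing $f_s(t)$ has $o\le2d$ and $|a|\le3d$. By (2), $f_{s-1}(0)\le|a|+o/10+C\eta d$. Hence $|a|\ge3d/4$, and $|t-a|+o$ is affine on the interval considered. ∎

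We call these functions *tents*. The apex of a tent is the point $(b_s-a_s)/2$.

Define
$$\operatorname{dev}(x)=\min_{\pm}\ \max_{s\in[-2,0],\,|t|\le d/4}\ |f_s(t)-d\mp t|/d,$$
$$\mathcal L_1=\{\operatorname{dev}\le1/100,\ 0<d\le w^{3/2}\},\qquad\mathcal L_2=\{\operatorname{dev}<1/50,\ 0<d<w^{5/4}\}.$$
The function $\operatorname{dev}$ is Lipschitz at scale $d$ near $\mathcal L_2$. So there is a smooth $\zeta:\{\hat\delta>0\}\to[0,1]$, equal to $1$ near $\mathcal L_1$ and supported in $\mathcal L_2$, with $|d\zeta|\le C/\hat\delta$.

On $\mathcal L_2$, orient $e$ so that the $f_s$ increase. By Lemma 3.3, $f_s(t)=a_s+t+O(\eta d)$ for $s\in[-1,0]$ and $-2d/3\le t\le d/5$. Therefore, on a ball of radius $d/C$ around $x\in\mathcal L_2$,
$$\hat\delta(\exp_xv)=d+\omega(v)+O(\eta d),\qquad J(\exp_xv)=J(x)+O(\eta d).\tag{5}$$

**Smoothing.** Embed $M$ in a Euclidean space, and extend $\hat\delta$ and $X$ to a tubular neighborhood by the projection and a lift. Let $k_r$ be a symmetric mollifier of radius $r$, and put $\Phi(x,r)=\hat\delta*k_r(x)$. On $\{\hat\delta>0\}$, the equation
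$$\delta(x)=\Phi(x,\theta\delta(x))$$
defines a smooth function $\delta=(1+O(\theta))\hat\delta$. Put
$$j=X\delta/\delta-\lambda .$$

**Lemma 3.4.** *Everywhere, $|d\delta|\le C$ and $j\ge-C\theta$. On $\mathcal L_2$,*
$$d\delta=\omega+O(\theta),\qquad \delta\,D^2\delta=O(\theta),\qquad |j|\le1/10,\qquad\delta\,dj=-j\,\omega+O(\theta).$$

*Proof.* We have $X\delta=(X\Phi)/(1-\theta\,\partial_r\Phi)$ and $X\Phi=(X\hat\delta)*k_r+\mathcal C_r[\hat\delta]$, where
$$\mathcal C_r[g](x)=\int g(y)\big[\operatorname{div}X(y)\,k_r(x-y)+(X(x)-X(y))\cdot\nabla k_r(x-y)\big]dy .$$
This operator vanishes on constants. Its value is bounded by $C$ times the oscillation of $g$ on $B(x,r)$, and its derivatives in $(x,r)$ by $C/r$ times that oscillation. With (4), this gives $j\ge-C\theta$.

On $\mathcal L_2$, use (5). For linear $g$ we have $\mathcal C_r[g]=g(X-X*k_r)$, whose gradient tends to zero with $w$. The remainders $O(\eta d)$ contribute $O(\eta/\theta)$ to first derivatives and $O(\eta/\theta^2d)$ to second derivatives. The variation of the radius $\theta\delta$ contributes $O(\theta)$ to $d\delta$, to $\delta D^2\delta$ and to $d(X\delta)$.

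This proves the first three estimates, together with $d(X\delta)=\lambda\,d\delta+O(\theta)$. The last estimate follows from $\delta\,dj=d(X\delta)-(\lambda+j)\,d\delta-\delta\,d\lambda$. ∎

### 3.3 The perturbation

**The push.** Put
$$\sigma(x)=\frac{\delta(x+\delta e/2)-\delta(x-\delta e/2)}{\delta(x)} .$$
Let $h$ be smooth and odd, with $0\le h'\le1$, equal to the identity on $[0,0.9]$ and constant on $[0.95,\infty)$. Set
$$P_1=\varepsilon\,\delta\,h(\sigma),\qquad \Gamma=-\varepsilon\,h'(\sigma)\,\delta\,d\sigma(e).$$
The field $P_1e$ does not depend on the sign of $e$. Since $\delta|d\sigma|\le C$, both $|dP_1|$ and $|\Gamma|$ are at most $C\varepsilon$.

Let $B,m,A$ be the values of $d\delta(e)$ at $x-\delta e/2$, $x$ and $x+\delta e/2$. Differentiation gives
$$\delta\,d\sigma(e)=-(B-A)-m\Big(\sigma-\frac{A+B}2\Big)+O(\theta).$$
At a good point, $\hat\delta$ is an average of tents up to $O(\eta d)$, and tents are concave. So, up to $O(\theta)$, we have $A\le\sigma\le B$ and $|m|\le1$. It follows that
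$$\delta\,d\sigma(e)\le-\tfrac12(B-A)+C\theta\quad\text{and}\quad\Gamma\ge-C\theta\qquad\text{at good points.}\tag{6}$$

**The correction.** Let $k$ be smooth, with $0\le k'\le1$, constant on $(-\infty,\tau/2]$ and equal to the identity on $[2\tau,\infty)$. On $\mathcal L_2$, with the orientation chosen above, set
$$P_2=\zeta\,\frac{\delta}{m}\Big(\varepsilon h(\sigma)(1-m)+k(j)-j-\sqrt\delta\Big).$$
By Lemma 3.4, $|P_2|\le C\tau\delta$ and $|dP_2|\le C\tau$. Here one uses that $k'(j)\ne1$ only when $|j|\le2\tau$.

Let $P=P_1+P_2$, extended by zero on $Z$ and cut off outside a fixed neighborhood of $H$. Define
$$Y=X+Pe .$$
The field $Y$ is $C^1$ outside $Z$. It is $C\varepsilon$-close to $X$ in the Lipschitz norm, and converges uniformly to $X$ as $w\to0$. The correction was chosen so that, near $\mathcal L_1$, we have the exact identity
$$Y\log\delta=Q:=\lambda+\varepsilon h(\sigma)+k(j)-\sqrt\delta .\tag{7}$$

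Classes are upper semicontinuous in the $C^0$ topology. So there are compact neighborhoods $U_w$, shrinking to $H$ with $w$, that contain the class of $p_{Y'}$ for every $C^1$ field $Y'$ near $X$ with $|Y'-X|\le|Y-X|$. They can be chosen independently of $\alpha$.

Let $\Omega$ be the maximal $Y$-invariant set in $U_w\setminus\operatorname{int}Z$. It is compact. It is disjoint from $Z$, since $Y=X$ on $Z$ and $\varphi_{-1}Z\subset\operatorname{int}Z$. Thus $\delta$ has a positive minimum $\delta_*$ on $\Omega$.

### 3.4 Estimates along orbits

Fix a $Y$-orbit $(y_t)$ in $\Omega$, and a central vector $v_t$ evolving under the linear Poincaré flow of $Y$. Put $W(t)=\log|v_t|-\log\delta(y_t)$.

Up to a term tending to zero with $w$, we have $DY-DX=e\otimes dP$. So the line $e$ is still invariant up to $O(\eta)$ over bounded times. By domination, the direction of $v_t$ is $O(\theta)$-close to $e$. Over a unit interval, $\log|v_t|$ increases by $\int(\lambda+dP(e))+O(\theta)$. Also
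$$\tfrac d{dt}\log\delta(y_t)=\lambda+j+Pm/\delta=\lambda+j+O(\varepsilon).\tag{8}$$
Subtracting, we get
$$W(n+1)-W(n)=-\int_n^{n+1}(j+\Gamma)\,dt+O(\tau).\tag{9}$$

The error in (9) could accumulate where $j$ and $\Gamma$ are both small. Identity (7) prevents this.

**Lemma 3.5.** *If $y_t\in\mathcal L_1$ for all $t\in[t_0,t_1]$, then $W(t_1)-W(t_0)\le C\theta-\frac14\sqrt{\delta_*}\,(t_1-t_0)$.*

*Proof.* Let $u=d\delta(v_t)/\delta$, which we may take positive. Then $\log u=W+O(\theta)$. The vector $v_t$ solves the variational equation up to a multiple $O(|v_t|)$ of $Y$. So (7) gives $\dot u=dQ(v_t)+O(|v_t|)$. We examine the terms of $dQ(v_t)$.

- If $h'(\sigma)\ne0$, then $\sigma\le0.95$ while $B=1+O(\theta)$. So $d\sigma(v_t)<0$ by (6).
- If $k'(j)\neq0$, then $j\ge\tau/2\gg\theta$. So $dj(v_t)<0$ by Lemma 3.4.
- The term $-\sqrt\delta$ contributes $-\frac12\sqrt\delta\,u$.
- The term $d\lambda(v_t)$ and the error are at most $C_\eta\,\delta\,u$, with $C_\eta$ independent of $w$.

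For small $w$ we get $\dot u\le-\frac14\sqrt\delta\,u$. ∎

**Lemma 3.6.** *There is $c_1>0$ such that, if $\delta(y_0)\le w^{7/4}$ and $\int_{-10}^{10}j^+\le c_1$, then $y_0$ is good. If moreover $\int_{-10}^{10}\Gamma^+\le\kappa$, then $y_0\in\mathcal L_1$.*

*Proof.* Take $x=y_0$. By (8), $\delta(y_s)$ is comparable with $d$ for $|s|\le10$. Thus $y_s$ is $C\varepsilon d$-close to $\varphi_sx$, and $\hat\delta(\varphi_sx)/D_s(x)=d+O(c_1+\varepsilon)d$. By (3),
$$f_s(0)=d+O(c_1+\varepsilon)d\qquad\text{for }|s|\le8 .$$
For small $c_1$, the points $y_s$ and $\varphi_sx$ are therefore good for $s\in[-5,0]$.

Under the second hypothesis, $\Gamma(y_s)\le\kappa$ for some $s\in[-4,-3]$. By (6), at this point either $|\sigma|>0.9$ or $B-A\le1/100$. In both cases, one of the tents being averaged has its apex at distance at least $0.44\,\delta(y_s)$ from $y_s$. After cho osing the orientation, there is thus $s_1\in[-5,-3]$ with
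$$f_{s_1}(t)=d+t+O(c_1+\varepsilon)d\qquad\text{for }|t|\le d/4 .$$
For $s\in[-2,0]$, (3) gives the corresponding lower bound for $f_s$. Concavity and the value of $f_s(0)$ give the upper bound. So $\operatorname{dev}(y_0)\le1/100$. ∎

It remains to treat the times at which the gaps are far away. This is where $\alpha$ is chosen.

**Lemma 3.7.** *There is $K_0$ such that the following holds for $w$ small, $\ell=K_0\log(1/w)$, and $\alpha$ small in terms of $w$. If $\delta(y_0)>w^{7/4}$, then $\int_{-\ell}^0j^+\ge\ell/(20K_0)$.*

*Proof.* Suppose not. By (1) and (8), $\delta(y_{-\ell})\ge w^2$. Since $\delta\le C_\eta w$ everywhere, (8) also gives $\int_{-\ell}^0\lambda(y_t)\,dt\ge-\ell/K_0$.

After subtracting the increments of $b$, the integrals of $\lambda$ over unit intervals are at most $2\eta$. For $K_0$ large, the maximal inequality then gives a time $t_*\in[-\ell/2,-\ell/4]$ such that
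$$\int_I\lambda\ge-\chi|I|-C_\eta$$
for every interval $I\subset[-\ell,0]$ having $t_*$ as an endpoint.

Iterate by $Y$ an $F$-disc of radius $w^3$ centered at $y_{-\ell}$, keeping only its part near the orbit. It expands at rate at least $\lambda+\beta/2$. So, for $K_0$ large, its image contains an $F$-disc centered at $y_{t_*}$, of radius $r$ independent of $w$. By (8) and Lemma 3.4, $\delta\ge w^{K_1}$ on this disc, with $K_1$ independent of $w$ and $\alpha$.

As $w\to0$, the points $y_{t_*}$ can accumulate only on points $z\in H$ with $S_t(z)+2\chi t$ bounded below. By Lemma 3.2 and compactness, the disc contains a point $y\in\Xi$ when $w$ is small. The segment $\varphi_{[-1,0]}y$ lies in $\Xi$ too.

By Lemma 3.1 and compactness, we can choose $\alpha$ so that $\delta_0\le w^{K_1+1}$ on $\Xi$. Then $\delta(y)\le Cw^{K_1+1}$, a contradiction. ∎

### 3.5 End of the proof

Divide $[0,N]$ into unit intervals. Call such an interval $I$:

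- *strong* if $\int_I(j^++\Gamma^+)\ge\kappa/21$;
- *bad* if the first hypothesis of Lemma 3.6 fails at one of its points;
- *marked* if it is bad, or within distance $11$ of a strong interval.

Let $G$ be the sum of $\int_I(j^++\Gamma^+)$ over the strong intervals. The following estimates hold up to terms independent of $N$.

Each bad interval meets a window on which $j^+$ has mean at least $c_2=\min(c_1,1/K_0)/20$. This is by definition, or by Lemma 3.7. Since $\kappa\ll c_2$, most of that integral comes from strong intervals. A covering argument gives
$$\#\{\text{bad}\}\le CG,\qquad\#\{\text{marked}\}\le CG/\kappa .$$
By (6) and (9), the total increment of $W$ over the marked intervals is at most
$$-G+C\varepsilon\,\#\{\text{bad}\}+C\tau\,\#\{\text{marked}\}\le-\tfrac34G .$$

On unmarked intervals the orbit lies in $\mathcal L_1$, by Lemma 3.6. Apply Lemma 3.5 to each maximal run of them. There are at most $CG/\kappa$ runs, so their errors $C\theta$ add up to at most $G/4$. Hence
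$$W(N)-W(0)\le-\tfrac12G-\tfrac14\sqrt{\delta_*}\,\#\{\text{unmarked}\}+\text{const}\le-cN+\text{const},$$
with $c>0$ uniform on $\Omega$. As $\log\delta$ is bounded on $\Omega$, the central bundle is uniformly contracted there.

Finally, cut $P$ off between the levels $\delta=\delta'/2$ and $\delta=\delta'$. This gives a $C^1$ field $Y'$ that is $C\varepsilon$-close to $X$. For small $\delta'$, its maximal invariant set in $U_w\setminus\operatorname{int}Z$ lies near $\Omega$, where $Y'=Y$, and so equals $\Omega$.

The set $Z$ is repelling for $Y'$. The class of $p_{Y'}$ is thus contained in $Z$ or disjoint from it. In the first case $p_{Y'}$ would be an orbit of $X$, hence equal to $p$, but $p$ is not in $Z$. So the class lies in $\Omega$, and Theorem 2 is proved. ∎

## 4. Geometry of neutral sets

A neutral set contains no periodic orbit, by (G1).

### 4.1 Entropy

**Lemma 4.1.** *A neutral set has zero topological entropy.*

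*Proof.* Suppose that it carries an ergodic measure $\mu$ of entropy $h>0$, and let $d=\dim M$. Fix a large $B$, then a small $\kappa$, then a small $\rho$. Put $r=e^{-\kappa n}$ with $n\to\infty$. Take $\varrho,T$ from (T2), for a small neighborhood of $X$.

A set of points $x$ of measure at least $1/2$ has the following properties, where $z=\varphi_{-T-1}x$.

1. The Bowen ball of $x$, of length $n$ and radius $2\rho$, has measure at most $e^{-hn/2}$.
2. $d(\varphi_tz,z)\ge\sqrt r$ for $1\le t\le2n$.
3. $d(\varphi_{t_0}z,z)<r/\varrho$ for some $t_0\in[1,r^{-2d}]$.

Property 1 is the Brin–Katok formula [BK]. Property 3 follows from Kac's formula, applied to a partition into $O(r^{-d})$ sets of diameter less than $r/\varrho$.

For property 2, a return at time $t$ forces the orbit to repeat itself during a further time $c\kappa n$, where $c>0$ depends only on $X$. The typical points with such a return are therefore covered by $e^{ht+\epsilon n}$ Bowen balls of measure at most $e^{-h(t+c\kappa n)+\epsilon n}$. Here $\epsilon\to0$ with $\rho$. The sum over $t$ tends to zero.

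Divide these points according to the positions of $x$ and $\varphi_nx$, to precision $r^{2B}$. One of the parts, $Q$, has measure at least a constant times $r^{4Bd}$. For small $\kappa$, more than $e^{hn/4}$ Bowen balls of radius $\rho$ are needed to cover it.

Fix $x\in Q$, and let $\Sigma=\varphi_{[-T,t_0+T]}z$. An orbit that is $r^B$-close to a point of $\Sigma$ follows it for a time $cB\kappa n$. So the segments of length $n$ that stay $r^B$-close to $\Sigma$ are covered by
$$(Cr^{-2d})^{1+1/(cB\kappa)}<e^{hn/8}$$
Bowen balls. Hence some $x'\in Q$ has a point $z'=\varphi_kx'$, with $0\le k\le n$, at distance more than $r^B$ from $\Sigma$.

By property 2, the segments of $x$ and $x'$ stay away from the tube of radius $r$ at $z$. Apply (T2) in this tube. We obtain a periodic orbit $\gamma$ that contains $\varphi_{[0,n]}x$ and lies in the union of $\Sigma$ and the tube.

Its strong unstable manifold passes within $r^{2B}$ of $x'$. Growth along $E\oplus L$ is subexponential. So this manifold contains an orbit that follows $x'$ within $r^{2B}e^{o(n)}$ until time $k$. In the same way, going backward from $\varphi_nx$, the strong stable manifold of $\gamma$ comes equally close to $z'$.

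Apply (T2) at $z'$ with radius $r^{3B/2}$. This tube avoids $\gamma$ and the first tube. We obtain a strong connection, contradicting (T4). ∎

### 4.2 Cross-sections

Call a neutral set $A$ *detached* if it is a union of chain-transitive sets, and has a neighborhood in which none of them is chain-related to a periodic orbit.

**Lemma 4.2.** *A detached set meets small normal discs in totally disconnected sets.*

*Proof.* A continuum in $A$ lies in a single chain-transitive subset of $A$. By (G3) and Lemma 2.3, no small continuum is central. So the diameter of a small continuum is the oscillation of $u$ or that of $s$. In the first case it grows exponentially forward, and keeps its type while it stays small. In the second case the same happens backward.

Suppose there are arbitrarily small continua of the first type. Iterate them until they reach a small fixed size, and take a Hausdorff limit. We obtain a continuum whose backward images all stay small. None of its subcontinua, nor any of their small forward images, can be of the second type.

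We can now select two separated subcontinua of definite size, let each regrow in bounded time, and repeat. As in [K], this gives positive entropy, contradicting Lemma 4.1. The second type is symmetric. ∎

So $A$ is the suspension of an aperiodic homeomorphism of a totally disconnected set, which lies in the interior of finitely many disjoint transverse discs [BW]. Using clopen Rokhlin towers, we can make all return times lie in $[N,3N]$, for any large $N$.

### 4.3 Minimality

**Lemma 4.3.** *A chain-transitive detached set $A$ is minimal.*

*Proof.* Let $K\subset A$ be minimal. The first case of (T5) is excluded by (G3) and Lemma 2.3. We show that every side is trapped in both directions.

Suppose that a side is not forward trapped. By (T4), (T6) and Lemma 4.2, $K$ contains arbitrarily close pairs for which $\Delta(x,y)$ and $\Delta(y,x)$ have strictly opposite signs. So, for some $y\in K$, the leaf $W^{ss}_{loc}(y)$ crosses the strong unstable saturation of an open half-curve on that side. Hence $A\rightsquigarrow\gamma$ for every periodic orbit $\gamma$ that is Hausdorff close to $K$.

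It suffices to find such a $\gamma$ with $\gamma\rightsquigarrow A$. If some side is not backward trapped, the symmetric argument does so. If all sides are backward trapped, take a periodic orbit near $K$. A strong stable leaf of $K$ meets its thin plaques tangent to $L\oplus F$. The intersection point converges backward to the required orbit.

This contradicts the fact that $A$ is detached. Reversing time, we conclude that all sides are trapped in both directions.

Now suppose that $z\in A\setminus K$. Fix a tube at $z$, as in (T2), that is disjoint from $K$. Take trapped plaques much thinner than its inner radius. Then take periodic orbits $\gamma,\gamma'$ Hausdorff close to $K$ and to $A$.

The strong unstable manifold of $\gamma$ meets a forward trapped plaque of $\gamma'$, and so passes near $z$. The same holds for its strong stable manifold. By (T2) we can connect them, contradicting (T4). ∎

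## 5. Removing the neutral sets: proof of Theorem 3

**Proposition 5.1.** *Suppose that the chain-recurrent set of a block $V$ is the union of a detached set $A$ and of hyperbolic classes. Then $A$ is empty.*

By (G5), it suffices to approximate $X$ by fields for which, robustly, all ergodic measures in $V$ are hyperbolic.

Take a section of $A$ with return times in $[N,3N]$. By neutrality, the central derivatives of the return map lie in $(2/b,b/2)$, for some $b\ge4$ with $\log b=o(N)$.

Divide the section of $A$ into very small clopen pieces, each with affine coordinates $(z,t)$, $z=(s,u)$, adapted to the splitting. On a neighborhood of each transition between two pieces, the return map $f=(f^z,f^t)$ has a derivative that is block diagonal and constant up to an error $\tau$. We can make $\tau$ as small as we wish with $N$ fixed.

By Lemma 4.1, there are neighborhoods $W_1\Subset W_2$ of the section of $A$ with the following property. For every map $C^0$-close to $f$, the orbit segments in $W_2$ indexed by $[-m,m]$ have at most $p_m=C2^{m/2}$ itineraries through the pieces. Here $C$ is independent of $m$.

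Hyperbolic classes are isolated, so only finitely many leave any given neighborhood of $A$. Set aside finitely many, so that the rest of the chain-recurrent set crosses the section inside $W_1$, at every return. Replace $X$ by an extremely close smooth field. The two perturbations below are $C^0$-arbitrarily small and supported away from the classes set aside. So we need only consider orbits that stay in $W_1$.

### 5.1 Making the strong bundles jointly integrable

We look for a map of the form
$$f_\pi(z,t)=\big(f^z(z,t),\ f^t(\pi(z,t),t)\big),$$
where $\pi$ is locally independent of $z$ near the maximal invariant set of $f_\pi$ in $\overline{W_1}$.

Let $\ell=2^{-m}$, with $m$ large. Let $\Pi$ be the compact convex set of maps $\pi$ that are $1$-Lipschitz for $|dz|+|dt|$ and satisfy $|\pi-z|\le20p_m\ell$. Note that $p_m\ell\to0$. For $\pi\in\Pi$, the map $f_\pi$ is $O(\tau)$-close to $f$ in the Lipschitz norm. By the cone conditions, two points with the same itinerary on $[-m,m]$ satisfy
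$$|\Delta z|\le\max(|\Delta t|/2,\ \ell).\tag{10}$$

Choose a continuous function $a_\pi$ with values in $[0,1]$, depending continuously on $\pi$, such that:

- $a_\pi=1$ within distance $\ell$ of the points whose $f_\pi$-orbit stays in $\overline{W_1}$ on $[-m,m]$;
- $a_\pi$ is supported within distance $2\ell$ of the points whose $f_\pi$-orbit stays in $W_2$ on $[-m,m]$.

For each coordinate $z_i$, define
$$\pi'_i(x)=\inf_c\Big(z_i(c(0))+\int_c\big(|dt|+(1-a_\pi)|dz|\big)\Big),$$
where $c$ runs over the paths ending at $x$. This function is $1$-Lipschitz, is at most $z_i$, and is locally independent of $z$ where $a_\pi=1$.

By (10), the support of $a_\pi$ is covered by $p_m$ tubes, on each of which $|\Delta z|\le|\Delta t|/2+10\ell$. Cut a path at its first entry into a tube and at its last exit from that tube, and continue with the remaining tubes. This gives $z_i-\pi_i'\le10p_m\ell$.

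Mollify $\pi'$ at scale $\ell/10$. We have defined a continuous map from $\Pi$ to itself, and Schauder's theorem gives a fixed point $\pi$, which is smooth.

Write $f_1=f_\pi$, and let $\Lambda_1$ be its maximal invariant set in $\overline{W_1}$. Then $f_1^t$ is locally independent of $z$ on the $\ell/2$-neighborhood of $\Lambda_1$. After a cutoff outside $W_2$, the map $f_1$ is the return map of a field $C^1$-close to $X$.

### 5.2 Making the center hyperbolic

Take $\epsilon\ll\ell$, and let $I_k=[k\epsilon,(k+1)\epsilon]$. When $(z,k\epsilon)$ is within $\ell/4$ of $\Lambda_1$, choose $c_k(z)$ in the middle third of $I_k$ such that
$$\operatorname{dist}\big(f_1^t(z,c_k(z)),\ \epsilon\mathbb Z\big)\ge\epsilon/(12b).$$
By Section 5.1, $c_k$ can be taken locally constant. Keep it unchanged within $\ell/8$ of $\Lambda_1$, and extend it smoothly with derivative $O(\epsilon/\ell)$.

Construct a diffeomorphism $g(z,t)=(z,g_z(t))$, preserving each $I_k$, as follows. Starting from both ends of $I_k$, let $g_z$ have slope $48b$ until its value comes within $\epsilon/(96b^2)$ of $c_k(z)$. Join the two parts with a slope between $1/(Cb^2)$ and $1/(3b)$, and smooth the corners.

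Call $(z,t)$ *inner* if $\operatorname{dist}(t,\epsilon\mathbb Z)>\epsilon/(24b)$. The map $f_2=f_1\circ g$ has the following properties near $\Lambda_1$.

1. At an inner point, the central derivative is less than $1/2$ and the image is inner.
2. At any other point, the central derivative exceeds $2$ or the image is inner.

Indeed, $|g_z(t)-c_k(z)|\le\epsilon/(48b^2)$ implies that the image is at distance at least $\epsilon/(16b)$ from $\epsilon\mathbb Z$.

For small $\epsilon$, the maximal invariant set of $f_2$ in $\overline{W_1}$ lies in the region where these properties hold. Each of its orbits is thus always expanding, or eventually always contracting, along the center. Since $\log b=o(N)$, the strong directions still dominate. The inequalities are strict, so all ergodic measures are hyperbolic for every nearby map.

It remains to realize $f_2$ by a flow. Join the identity to $g$ by diffeomorphisms $g^{(s)}$, $0\le s\le1$, which preserve each $I_k$, with $\partial_tg^{(s)}$ proportional to $(\partial_tg)^s$ on $I_k$. Smooth them near the endpoints. The generating vertical field has $t$-derivative $O(\log b)$, while its size and its $z$-derivative tend to zero with $\epsilon$.

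Run this isotopy during time $N/2$, in the disjoint flow boxes issuing from the section. The vertical direction and the horizontal planes are arbitrarily close to $L$ and to $E\oplus F$. So the $C^1$ size of the added field is $O(\log b/N)+o(1)$, which is small for $N$ large. This proves Proposition 5.1. ∎

### 5.3 End of the proof

Suppose that Theorem 3 fails for $K$ in a small closed neighborhood $U$. The class of $K$ in $\operatorname{Inv}(U)$ contains no periodic orbit, so it carries no hyperbolic ergodic measure. It is therefore neutral. Shrinking $U$, it is detached, and it equals $K$ by Lemma 4.3.

By Conley's theory, $K$ has arbitrarily small neighborhoods $V$ that are blocks. Choose one so small that:

- $\operatorname{Inv}(V)$ has a central splitting with $E,F$ uniform;
- its central exponents lie in $(-\eta_0,\eta_0)$;
- its continua in normal discs are much smaller than the central plaques.

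The last condition can be met by Lemma 4.2.

*Claim. Every class $H$ of $V$ containing a periodic orbit is hyperbolic.*

We may assume that the periodic orbits of $H$ are attracting along $L$. Apply (T5) to $H$.

Suppose first that $H$ contains a central segment. Take a periodic point $q\in H$ near an interior point of the segment. Project the segment along strong unstable leaves to the plaque of $q$ tangent to $E\oplus L$. The image contains a small arc in $W^s_{loc}(q)$ that crosses $W^{ss}_{loc}(q)$. This arc lies in $H$.

If the crossing point is not $q$, then (T2) creates a strong connection, contradicting (T4). If it is $q$, then all backward images of the arc remain small, by the choice of $V$. The arc then lies in the central curve of $q$. Its points other than $q$ converge backward to a periodic orbit of $H$ that is not attracting along $L$. This contradicts (G2).

So all sides of $H$ are forward trapped. None is backward trapped, because of the periodic orbits. Hence uniform plaques tangent to $E\oplus L$ lead to $H$.

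Suppose that $H$ is not hyperbolic. By Lemma 2.2, periodic orbits $\gamma_n$ with central exponent tending to zero accumulate inside $H$. A strong unstable leaf of $H$ meets their trapped plaques, whose size can be taken to tend to zero. It thus leads to periodic orbits $\gamma_n'$ in those plaques, whose central exponents also tend to zero. The strong unstable manifolds of $\gamma_n'$ cross the plaques of $H$, so $\gamma'_n\subset H$. Then $H$ is weak and satisfies $(*)$, contradicting Theorem 2. The claim is proved.

Hyperbolic classes are isolated, so the union $A$ of the aperiodic classes of $V$ is compact. It carries no hyperbolic ergodic measure, so it is neutral and detached. It contains $K$, which contradicts Proposition 5.1. ∎

## References

- [ABCDW] F. Abdenur, C. Bonatti, S. Crovisier, L. Díaz, L. Wen, *Periodic points and homoclinic classes*, Ergodic Theory Dynam. Systems 27 (2007).
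- [ACP] G. Alberti, M. Csörnyei, D. Preiss, *Structure of null sets in the plane and applications*, European Congress of Mathematics, EMS (2005).
- [AR] A. Arroyo, F. Rodriguez Hertz, *Homoclinic bifurcations and uniform hyperbolicity for three-dimensional flows*, Ann. Inst. H. Poincaré Anal. Non Linéaire 20 (2003).
- [BC] C. Bonatti, S. Crovisier, *Récurrence et généricité*, Invent. Math. 158 (2004).
- [BD] C. Bonatti, L. Díaz, *Robust heterodimensional cycles and $C^1$-generic dynamics*, J. Inst. Math. Jussieu 7 (2008).
- [BGV] C. Bonatti, N. Gourmelon, T. Vivier, *Perturbations of the derivative along periodic orbits*, Ergodic Theory Dynam. Systems 26 (2006).
- [BGW] C. Bonatti, S. Gan, L. Wen, *On the existence of non-trivial homoclinic classes*, Ergodic Theory Dynam. Systems 27 (2007).
- [BK] M. Brin, A. Katok, *On local entropy*, Lecture Notes in Math. 1007 (1983).
- [BW] R. Bowen, P. Walters, *Expansive one-parameter flows*, J. Differential Equations 12 (1972).
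- [C1] S. Crovisier, *Periodic orbits and chain-transitive sets of $C^1$-diffeomorphisms*, Publ. Math. IHÉS 104 (2006).
- [C2] S. Crovisier, *Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems*, Ann. of Math. 172 (2010).
- [C3] S. Crovisier, *Partial hyperbolicity far from homoclinic bifurcations*, Adv. Math. 226 (2011).
- [CP] S. Crovisier, E. Pujals, *Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms*, Invent. Math. 201 (2015).
- [CY1] S. Crovisier, D. Yang, *On the density of singular hyperbolic three-dimensional vector fields: a conjecture of Palis*, arXiv:1404.5130.
- [CY2] S. Crovisier, D. Yang, *Homoclinic tangencies and singular hyperbolicity for three-dimensional vector fields*, arXiv:1702.05994.
- [GY] S. Gan, D. Yang, *Morse–Smale systems and horseshoes for three-dimensional singular flows*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
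- [H] S. Hayashi, *Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows*, Ann. of Math. 145 (1997).
- [K] H. Kato, *Continuum-wise expansive homeomorphisms*, Canad. J. Math. 45 (1993).
- [L1] S. Liao, *An existence theorem for periodic orbits*, Acta Sci. Natur. Univ. Pekinensis (1979).
- [L2] S. Liao, *Obstruction sets II*, Acta Sci. Natur. Univ. Pekinensis (1981).
- [P] J. Palis, *A global perspective for non-conservative dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).
- [PS] E. Pujals, M. Sambarino, *Homoclinic tangencies and hyperbolicity for surface diffeomorphisms*, Ann. of Math. 151 (2000).
- [W1] L. Wen, *On the $C^1$ stability conjecture for flows*, J. Differential Equations 129 (1996).
- [W2] L. Wen, *Homoclinic tangencies and dominated splittings*, Nonlinearity 15 (2002).
- [W3] L. Wen, *Generic diffeomorphisms away from homoclinic tangencies and heterodimensional cycles*, Bull. Braz. Math. Soc. 35 (2004).
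- [W4] L. Wen, *A uniform $C^1$ connecting lemma*, Discrete Contin. Dyn. Syst. 8 (2002).
- [WX] L. Wen, Z. Xia, *$C^1$ connecting lemmas*, Trans. Amer. Math. Soc. 352 (2000).
- [XZ] Q. Xiao, Z. Zheng, *$C^1$ weak Palis conjecture for nonsingular flows*, Discrete Contin. Dyn. Syst. 38 (2018).
- [YY] F. Yang, J. Yang, *Aperiodic classes, Newhouse phenomenon and the strong Palis conjecture: a research announcement*, arXiv:2612.26711.
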